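\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{|D|}
\newcommand{\Ha}{H^{\frac\alpha2}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Av}{\mathrm{Av}_n}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks

\begin{document}

\title{Finite time blow up for the $L^2$ critical dispersion generalized Benjamin-Ono equations, for all but finitely many dispersions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study negative energy solutions of
$$u_t-\partial_x\DD^\alpha u+|u|^{2\alpha}\partial_xu=0,\qquad 1<\alpha\le2,$$
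with mass slightly above that of the ground state. Kenig, Martel and Robbiano proved that they blow up in finite or infinite time when $\alpha$ is close to $2$.

First, we show that, for all but finitely many $\alpha$, the linearized flow around the soliton has no nonzero imaginary eigenvalue.

Second, for each such $\alpha$, we prove that all these solutions blow up, with the ground state as profile and with a quantitative bound on the growth of the energy norm. The blow up time is finite as soon as $\int_{x>X}u_0^2=O(X^{-\kappa})$ for some $\kappa>1-\frac1\alpha$. For the critical gKdV equation ($\alpha=2$), this lowers the exponent $\kappa=6$ of Martel and Merle to any $\kappa>\frac12$.
\end{abstract}

\section{Introduction}

This paper is concerned with the dispersion generalized Benjamin-Ono equations (dgBO)
\begin{equation}\label{dgBO}
u_t-\partial_x\DD^\alpha u+\partial_xf(u)=0,\qquad f(u)=\frac{|u|^{2\alpha}u}{2\alpha+1},\qquad (t,x)\in\RR\times\RR,
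\end{equation}
where $u$ is real valued, $D=-i\partial_x$ and $1\le\alpha\le2$. The endpoints are the modified Benjamin-Ono equation ($\alpha=1$) and the critical gKdV equation ($\alpha=2$). The flow preserves the mass $\int u^2$ and the energy
$$E(u)=\int\Big(\big|\DD^{\frac\alpha2}u\big|^2-\frac{|u|^{2\alpha+2}}{(\alpha+1)(2\alpha+1)}\Big).$$
If $u$ is a solution, so is $\pm\lambda^{-\frac12}u(\lambda^{-1-\alpha}t,\lambda^{-1}(x-x_0))$, and the two have the same mass.

For $1<\alpha\le2$, each $u_0\in\Ha$ generates a maximal solution $u\in C([0,T),\Ha)$ with constant mass and energy, and $\|u(t)\|_{\Ha}\to\infty$ as $t\to T$ if $T<\infty$. See \cite[Theorem 1]{KMR} for $\alpha<2$ and \cite{KPV} for $\alpha=2$. These are the solutions considered below.

\subsection{The linearized flow around the soliton}

Let $Q=Q_\alpha$ be the ground state, that is, the even positive solution of
\begin{equation}\label{eqQ}
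\DD^\alpha Q+Q-f(Q)=0
\end{equation}
which optimizes the Gagliardo-Nirenberg inequality. For $\alpha<2$, its uniqueness is due to Frank and Lenzmann \cite{FL}. Linearizing \eqref{dgBO} around the soliton $Q(x-t)$ gives $w_t=\partial_xLw$, where
$$L=\DD^\alpha+1-V,\qquad V=Q^{2\alpha}.$$

\begin{definition}[Exceptional dispersions]
We denote by $\cX$ the set of $\alpha\in[1,2]$ for which the equation $\partial_xLw=i\omega w$ has a solution with $\omega\in\RR\setminus\{0\}$ and $w\in L^2(\RR;\CC)\setminus\{0\}$.
\end{definition}

The linear Liouville property, proved in \cite{MM0,Ma} for $\alpha=2$ and by perturbation in \cite{KMR} on some interval $[\alpha_0,2]$, shows that $\cX$ does not meet this interval. Our first result concerns the whole range.

\begin{theorem}[Absence of embedded eigenvalues]\label{TH1}
The set $\cX$ is a finite subset of $[1,2)$.
\end{theorem}

\subsection{Blow up in finite time}

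Our main result is the following.

\begin{theorem}[Blow up]\label{TH2}
Let $\alpha\in(1,2]\setminus\cX$. There exist $\beta_0,C>0$ with the following property. Let $u_0\in\Ha$ satisfy
\begin{equation}\label{hyp}
E_0:=E(u_0)<0,\qquad \beta:=\int u_0^2-\int Q^2\le\beta_0,
\end{equation}
and let $u$ be the corresponding maximal solution on $[0,T)$, $0<T\le\infty$.
\begin{itemize}
\item[\rm(i)] We have $\|\DD^{\frac\alpha2}u(t)\|_{L^2}\to\infty$ as $t\to T$, and
\begin{equation}\label{rate}
\int_0^T\big\|\DD^{\frac\alpha2}u(t)\big\|_{L^2}^{-\frac{2(\alpha-1)}\alpha}\,dt\le\frac{C\beta}{E_0^2}.
\end{equation}
Moreover, there exist a sign $\pm$ and functions $\lambda(t)\to0$, $\rho(t)$ such that, as $t\to T$,
$$\pm\lambda(t)^{\frac12}u\big(t,\lambda(t)\cdot+\rho(t)\big)\to Q\quad\text{in }\dot H^{\frac\alpha2}\cap L^\infty .$$
\item[\rm(ii)] If in addition
\begin{equation}\label{decay}
\sup_{X\ge1}\ X^{\kappa}\int_X^\infty u_0^2(x)\,dx<\infty\quad\text{for some }\kappa>1-\frac1\alpha,
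\end{equation}
then $T<\infty$.
\end{itemize}
\end{theorem}

For instance, $u_0=(1+\epsilon)Q$ blows up in finite time for all small $\epsilon>0$. Without any decay assumption, \eqref{rate} gives $\sup_{[0,t]}\|\DD^{\frac\alpha2}u\|_{L^2}\ge c\,(E_0^2t/\beta)^{\frac\alpha{2\alpha-2}}$ for $t<T$.

For $\alpha=2$, blow up in finite or infinite time under \eqref{hyp} is due to Merle \cite{Me}. Martel and Merle identified the profile in \cite{MM1}, and proved in \cite{MM2} that $T<\infty$ under \eqref{decay} with $\kappa=6$. With stronger decay, Martel, Merle and Rapha\"el \cite{MMR1} obtained the exact blow up rate, a question that we do not address. Other rates are constructed in \cite{MMR3,MP2}, and the introduction of \cite{MP2} contains a recent survey.

In the nonlocal case, Kenig, Martel and Robbiano \cite[Theorem 2]{KMR} extended Merle's theorem to $\alpha\in(\alpha_0,2)$, and Martel and Pilod \cite{MP1} constructed a minimal mass blow up solution for $\alpha=1$. Theorem \ref{TH2} contains the blow up theorem of \cite{KMR}. To our knowledge, blow up under \eqref{hyp} was not known for $\alpha$ away from $2$, and finite time blow up of negative energy solutions was not known for any $\alpha\in(1,2)$. Estimate \eqref{rate} and the range of $\kappa$ in \eqref{decay} appear to be new also for $\alpha=2$.

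\begin{remark}
We expect $\cX$ to be empty, but we do not prove this, and the proof of Theorem~\ref{TH1} does not locate its possible elements. The endpoint $\alpha=1$ is not covered by Theorem \ref{TH2}.
\end{remark}

The proofs rest on the following ingredients.
\begin{itemize}
\item Analyticity in $\alpha$. Pego and Weinstein \cite{PW} used the analyticity of the Evans function to exclude nonzero eigenvalues for gKdV, for all but finitely many powers. We replace this ODE tool by a Fredholm determinant, continued by complex dilations as in \cite{AC}. Eigenvalues are kept away from $0$ and $\infty$ by the virial identity for $Lw$, which comes from \cite{Ma,KM}. We need its coercivity only up to one direction, and this holds for every $\alpha$.
\item Monotonicity. As in \cite{MM0,Me,KM,KMR}, we use variants of the Kato identity \cite{Ka}. An exact commutator formula replaces the pseudo-differential estimates of \cite{KMR}. We apply it on an arbitrarily large scale, in the manner of the first virial estimate of \cite{KMM}.
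\item An integrated local decay estimate (Proposition \ref{PRloc}). It takes the place of the nonlinear Liouville theorem and of the invariant $\int u$ in \cite{Me,KMR}, and of the coercive virial functional in \cite{MM2,MMR1}. It is proved by compactness on time averages of the covariance of the error. The last step is a form of Flytzanis' observation \cite{Fl} that a linear map with an invariant covariance has unimodular eigenvalues.
\end{itemize}

\subsection{Plan of the paper}

Section 2 deals with the ground states and Section 3 proves Theorem \ref{TH1}. Modulation and monotonicity are set up in Section 4. The local decay estimate is proved in Section 5, and Theorem \ref{TH2} in Section 6.

We write $(g,h)=\int g\bar h$, $\|g\|=\|g\|_{L^2}$, $\hat g(\xi)=\int e^{-ix\xi}g(x)dx$, $\jb x=(1+x^2)^{\frac12}$, and
$$\Lambda=\tfrac12+x\partial_x,\qquad \cN=\operatorname{span}\{\Lambda Q,Q'\},\qquad \zeta(x)=\jb x^{-1-\alpha}.$$

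\section{Properties of the ground states}

\subsection{Known results}

\begin{proposition}\label{PRQ}
Let $1\le\alpha\le2$.
\begin{itemize}
\item[\rm(i)] $Q\in H^{1+\alpha}\cap C^\infty$, $xQ'\le0$ and $Q+\jb x|Q'|\le C\zeta$. If $\alpha<2$, then $Q\ge c\,\zeta$ with $c>0$.
\item[\rm(ii)] For all $v\in\Ha$,
\begin{equation}\label{GN}
E(v)\ge\Big(1-\frac{\|v\|^{2\alpha}}{\|Q\|^{2\alpha}}\Big)\big\|\DD^{\frac\alpha2}v\big\|^2,
\end{equation}
with equality exactly for the multiples of the dilates and translates of $Q$.
\item[\rm(iii)] $\ker L=\operatorname{span}\{Q'\}$, $L\Lambda Q=-\alpha Q$, $LQ=-2\alpha f(Q)$, and $(Lw,w)\ge0$ if $(w,Q)=0$.
\item[\rm(iv)] If $\alpha<2$, then $Q$ is the only even positive $\Ha$ solution of \eqref{eqQ} whose linearized operator has exactly one negative eigenvalue, counted with multiplicity.
\item[\rm(v)] There exists $\alpha_0\in[1,2)$ such that, for $\alpha\in[\alpha_0,2]$, any solution of $w_t=\partial_xLw$ on $\RR\times\RR$ which is bounded in $\Ha$ and satisfies $\lim_{B\to\infty}\sup_t\int_{|x|>B}w^2=0$ is a constant multiple of $Q'$.
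\end{itemize}
\end{proposition}

For (i)--(iii), see \cite[Proposition 1]{KMR}, \cite{FL} and \cite[Proposition 3.1]{FLS}; the case $\alpha=2$ is classical. Item (iv) is \cite[Theorem 4]{FLS}, and (v) is \cite[Proposition 2]{KMR}.

By (iii), $\partial_xL$ maps $\cN$ into itself and is nilpotent there. Also,
\begin{equation}\label{null}
w\in\Ha,\ (w,Q)=0,\ (Lw,w)\le0\quad\Longrightarrow\quad Lw\in\CC Q\quad\Longrightarrow\quad w\in\cN.
\end{equation}
Finally, $\int\Lambda Q=-\frac12\int Q\neq0$.

\subsection{Analytic dependence on the dispersion and on dilations}

\begin{lemma}\label{LEan}
Let $\alpha_*\in[1,2)$, and let $Y$ be the Banach space of even bounded continuous functions $\RR\to\CC$. There is a holomorphic map $(\alpha,\theta)\mapsto g_{\alpha,\theta}\in Y$, defined near $(\alpha_*,0)$ in $\CC^2$, such that $\re g_{\alpha,\theta}\ge c>0$ and
$$Q_\alpha(e^\theta x)=\jb x^{-1-\alpha}g_{\alpha,\theta}(x)\qquad\text{for real }\theta\text{ and real }\alpha\ge1.$$
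\end{lemma}

\begin{proof}
For real parameters, rotating the contour in $\frac1\pi\re\int_0^\infty e^{i|x|\xi}(1+\xi^\alpha)^{-1}d\xi$ gives the classical formula for the convolution kernel of $(1+e^{-\alpha\theta}\DD^\alpha)^{-1}$:
$$G_{\alpha,\theta}(x)=\frac{e^\theta\sin\frac{\pi\alpha}2}{\pi}\int_0^\infty\frac{r^\alpha\exp(-re^\theta|x|)}{1+2r^\alpha\cos\frac{\pi\alpha}2+r^{2\alpha}}\,dr,\qquad x\ne0.$$
We take this as a definition for complex $(\alpha,\theta)$ near $(\alpha_*,0)$. The denominator has modulus at least $c(1+r^{\re\alpha})^2$. This is clear for small and large $r$, and follows by continuity for the other values, since $\alpha_*<2$. Hence $|G_{\alpha,\theta}(x)|\le C\min(|x|^{-\frac12},|x|^{-1-\re\alpha})$. Using $\jb x\le2\jb{x-y}\jb y$, we see that
$$k_{\alpha,\theta}(x,y)=\jb x^{1+\alpha}G_{\alpha,\theta}(x-y)\jb y^{-(1+\alpha)(2\alpha+1)}$$
satisfies $|k_{\alpha,\theta}(x,y)|\le C(1+|x-y|^{-\frac12})\jb y^{-3}$.

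The operators $\mathcal K_{\alpha,\theta}$ with these kernels are therefore uniformly bounded on $Y$. Since $\mathcal K_{\alpha,\theta}h(x)$ is holomorphic for each $h$ and $x$, they are holomorphic in operator norm, by Cauchy's formula. The function $|x|^{1+\alpha_*}G_{\alpha_*,0}(x)$ has a limit at infinity. By uniform integrability, $x\mapsto k_{\alpha_*,0}(x,\cdot)\in L^1$ thus extends continuously to $[-\infty,\infty]$. So $\mathcal K_{\alpha_*,0}$ is compact, by the Arzel\`a-Ascoli theorem.

Consider in $Y$ the equation
$$g-\tfrac1{2\alpha+1}\mathcal K_{\alpha,\theta}(g^{2\alpha+1})=0.$$
At $(\alpha_*,0)$ it is solved by $g_*=\jb x^{1+\alpha_*}Q_{\alpha_*}$, which lies between two positive constants. Hence the left-hand side is holomorphic near $(\alpha_*,0,g_*)$. Its differential in $g$ at this point is a compact perturbation of the identity. If $h$ is in its kernel, then $\jb x^{-1-\alpha_*}h$ is an even element of $\ker L$, so $h=0$. The implicit function theorem provides $g_{\alpha,\theta}$. For real parameters it is real, by uniqueness.

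Let $\theta$ and $\alpha\ge1$ be real. Then $U=\jb x^{-1-\alpha}g_{\alpha,\theta}$ is even, positive, and solves $e^{-\alpha\theta}\DD^\alpha U+U=f(U)$. In particular $U\in H^{1+\alpha}$. The compact self-adjoint operator $U^\alpha(1+e^{-\alpha\theta}\DD^\alpha)^{-1}U^\alpha$ is norm continuous in $(\alpha,\theta)$. By the Birman-Schwinger principle and Proposition \ref{PRQ} (iii), it has exactly two eigenvalues in $[1,\infty)$ at $(\alpha_*,0)$, hence at most two nearby. These are $2\alpha+1$ and $1$, with eigenfunctions $U^{\alpha+1}$ and $U^\alpha U'$. So the linearized operator at $U$ has exactly one negative eigenvalue, and $U=Q_\alpha(e^\theta\cdot)$ by Proposition \ref{PRQ} (iv).
\end{proof}

\section{Absence of embedded eigenvalues}

Set $\Omega(\xi)=\xi+\xi|\xi|^\alpha$. The eigenvalue equation reads
\begin{equation}\label{ev}
DLw=\omega w,\qquad\text{that is,}\qquad(\Omega(\xi)-\omega)\hat w=\xi\hat F,\quad F=Vw.
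\end{equation}
An $L^2$ solution belongs to $H^\alpha$. Applying Proposition \ref{PRQ} (v) to $\re(e^{i\omega t}w)$, we obtain
\begin{equation}\label{near2}
\cX\cap[\alpha_0,2]=\emptyset.
\end{equation}
Let $\Sigma$ be the set of $(\alpha,\omega)\in[1,2)\times(0,\infty)$ for which \eqref{ev} has a nonzero $L^2$ solution. By complex conjugation, $\cX$ is the projection of $\Sigma$ on the first factor.

\subsection{Bounds on the eigenvalues by a virial argument}

\begin{lemma}\label{LEbd}
If $(\alpha_n,\omega_n)\in\Sigma$ and $\alpha_n\to\alpha_*\in[1,2)$, then $\omega_n$ stays in a compact subset of $(0,\infty)$.
\end{lemma}

\begin{proof}
We drop the index $n$; all constants are independent of $n$. By Lemma \ref{LEan}, $Q\le C\jb x^{-2}$, and $Q_{\alpha_n}\to Q_{\alpha_*}$ in $L^2\cap L^\infty$. By \eqref{eqQ}, $\|\DD^\alpha Q\|+\|Q'\|\le C$.

Let $w\neq0$ solve \eqref{ev}, and set $v=Lw$. Then $Dv=\omega w$, so $v\in H^{1+\alpha}\setminus\{0\}$ and $LDv=\omega v$. Let $\xi_0>0$ be defined by $\Omega(\xi_0)=\omega$. By the decay of $V$, $\hat F\in H^2$, and $\hat w\in L^2$ forces $\hat F(\xi_0)=0$. Hardy's inequality then gives $\hat v=\omega\hat F/(\Omega-\omega)\in H^1$, that is, $xv\in L^2$.

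Let $H=L+\alpha\DD^\alpha-xV'$. For $z\in H^{1+\alpha}$ with $xz\in L^2$, Plancherel's formula and integration by parts give
\begin{equation}\label{vir}
(Hz,z)=-2\re(Lz',xz).
\end{equation}
Thus $(Hv,v)=(HQ,Q)=0$. Next, by the Sobolev inequality,
$$\int V|z|^2\le C\|z\|_{L^4}^2\le C\big\|\DD^{\frac14}z\big\|^2\le\tfrac12\|z\|^2+C\big\|\DD^{\frac\alpha2}z\big\|^2 .$$
Hence $\frac12\|z\|^2\le(Lz,z)+C\|\DD^{\frac\alpha2}z\|^2$. Since $xV'\le0$ and $L\ge0$ on $Q^\perp$, it follows that
\begin{equation}\label{coH}
\|z\|^2\le C(Hz,z)\qquad\text{if }(z,Q)=0.
\end{equation}
In particular $(v,Q)\ne0$, and we may normalize $v=Q+z$ with $(z,Q)=0$.

\emph{Upper bound.} The function $HQ=LQ+\alpha\DD^\alpha Q-2\alpha xVQ'$ is bounded in $L^2$, and $(Hz,z)=-2\re(HQ,z)$. So $\|z\|\le C$ by \eqref{coH}. Therefore
$$\omega\|Q\|^2=(LDv,Q)=(v,DLQ)\le2\alpha\|VQ'\|\,\|v\|\le C.$$

\emph{Lower bound.} We have $Lz'=i\omega(Q+z)$, so \eqref{vir} gives $(Hz,z)\le2\omega\|xQ\|\,\|z\|$. By \eqref{coH}, $h=z/\omega$ is bounded in $L^2$. It solves $LDh=Q+\omega h$. Hence
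$$\|h'\|_{H^1}\le C\big\|(1+\DD^\alpha)h'\big\|\le C(\|h'\|+1),$$
and $h$ is bounded in $H^2$ by interpolation. Suppose that $\omega_n\to0$ along a subsequence. A weak limit $h_*\in H^2$ then solves $LDh_*=Q$ with $\alpha=\alpha_*$. Thus $Dh_*=-\frac1{\alpha_*}\Lambda Q+cQ'$, an integrable function with nonzero integral. This is impossible, since $h_*$ tends to $0$ at $\pm\infty$.
\end{proof}

\subsection{A Fredholm determinant}

We use the regularized determinant $\det_2$, see \cite[Chapter 9]{Si}. The map $K\mapsto\det_2(I-K)$ is holomorphic on the Hilbert-Schmidt class, depends only on the nonzero eigenvalues of $K$ with their multiplicities, and vanishes exactly when $1$ is an eigenvalue. Recall also that the Hilbert-Schmidt norm of $g(x)p(D)$ is $(2\pi)^{-\frac12}\|g\|\,\|p\|$. For $\alpha\in[1,2)$ and $\im\omega>0$, set
$$p_\omega(\xi)=\frac\xi{\Omega(\xi)-\omega},\qquad K_\omega=Q^\alpha p_\omega(D)Q^\alpha,\qquad d(\alpha,\omega)={\det}_2(I-K_\omega)={\det}_2(I-Vp_\omega(D)).$$

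\begin{lemma}\label{LEdet}
The following holds.
\begin{itemize}
\item[\rm(i)] $d(\alpha,\omega)\ne0$ for $\im\omega>0$.
\item[\rm(ii)] For $\omega>0$, $\lim_{\epsilon\downarrow0}d(\alpha,\omega+i\epsilon)$ exists, and it is zero if and only if $(\alpha,\omega)\in\Sigma$.
\item[\rm(iii)] Each $(\alpha_*,\omega_*)\in[1,2)\times(0,\infty)$ has a neighborhood in $\CC^2$ carrying a holomorphic function $\tilde d$ which agrees with $d$ when $\alpha\geq1$ is real and $\im\omega>0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $g=K_\omega g$ and $w=p_\omega(D)(Q^\alpha g)\in H^\alpha$. Then $g=Q^\alpha w$ and $DLw=\omega w$. Pairing with $Q$ gives $(w,Q)=0$. Pairing with $Lw\in H^1$ shows that $\omega(w,Lw)$ is real, so $(Lw,w)=0$. By \eqref{null}, $w\in\cN$. Since $DL$ is nilpotent on $\cN$, we get $w=0$.

(ii) Let $\Omega(\xi_0)=\omega$. The function $\Omega$ is analytic near $\xi_0>0$ and $\Omega'(\xi_0)>0$. So $\Omega(\xi)=\omega+i\epsilon$ has a root $\xi_\epsilon\to\xi_0$ with $\im\xi_\epsilon>0$. Write
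$$p_{\omega+i\epsilon}(\xi)=\frac{c_\epsilon}{\xi-\xi_\epsilon}+r_\epsilon(\xi),\qquad c_\epsilon=\frac{\xi_\epsilon}{\Omega'(\xi_\epsilon)}\to c_0>0.$$
Then $|r_\epsilon|\le C\jb\xi^{-1}$, and $r_\epsilon$ converges a.e., hence in $L^2$, to a real function $r_0$. The convolution kernel of $(D-\xi_\epsilon)^{-1}$ is $ie^{i\xi_\epsilon x}\mathbf 1_{x>0}$, which is bounded by $1$. Thus $K_{\omega+i\epsilon}$ converges in Hilbert-Schmidt norm to an operator $K$, and the limit in (ii) is $\det_2(I-K)$.

For $g\in L^2$, set $F=Q^\alpha g$. Since $Q^\alpha\le C\jb x^{-2}$, we have $\hat F\in H^2\subset C^1$. From the kernel of $K$,
$$\im(Kg,g)=\tfrac{c_0}2|\hat F(\xi_0)|^2.$$
Moreover, if $\hat F(\xi_0)=0$, then $w=p_\omega(D)F\in L^2$ and $Kg=Q^\alpha w$, by dominated convergence. Consequently, if $Kg=g\ne0$, then $F=Vw$ and $w\neq0$ solves \eqref{ev}. Conversely, if $w\in L^2$ solves \eqref{ev}, then $\widehat{Vw}(\xi_0)=0$, and $g=Q^\alpha w$ satisfies $Kg=g$.

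(iii) With $g_{\alpha,\theta}$ given by Lemma \ref{LEan}, define
$$V_{\alpha,\theta}=\jb x^{-2\alpha(1+\alpha)}g_{\alpha,\theta}^{2\alpha},\qquad\Omega_{\alpha,\theta}(\xi)=e^{-\theta}\xi+e^{-(1+\alpha)\theta}\xi|\xi|^\alpha,\qquad p_{\alpha,\theta,\omega}(\xi)=\frac{e^{-\theta}\xi}{\Omega_{\alpha,\theta}(\xi)-\omega},$$
and $\Delta(\alpha,\theta,\omega)=\det_2(I-V_{\alpha,\theta}\,p_{\alpha,\theta,\omega}(D))$. The map $V_{\alpha,\theta}$ is holomorphic with values in $L^2$. Near any point with $(\alpha,\theta)$ close to $(\alpha_*,0)$ and $\omega\notin\Omega_{\alpha,\theta}(\RR)$, we have $|p_{\alpha,\theta,\omega}(\xi)|\le C\jb\xi^{-\frac34}$. Hence $p_{\alpha,\theta,\omega}$ is holomorphic there with values in $L^2$, and $\Delta$ is holomorphic. For real $\theta$, real $\alpha\ge1$ and $\im\omega>0$, conjugation by the unitary dilation $g\mapsto e^{\frac\theta2}g(e^\theta\cdot)$ shows that $\Delta(\alpha,\theta,\omega)=d(\alpha,\omega)$.

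Fix $\vartheta_0\in(0,\frac\pi6)$ small, and let $\alpha\geq 1$ be real and close to $\alpha_*$. For $0\le\vartheta\le\vartheta_0$, we have
$$\re\Omega_{\alpha,i\vartheta}(\xi)\le0\ \text{ if }\xi\le0,\qquad\im\Omega_{\alpha,i\vartheta}(\xi)\le0\ \text{ if }\xi>0,$$
and the last inequality is strict if $\vartheta>0$. So if $\re\omega>0$ and $\im\omega>0$, the function $\Delta(\alpha,\cdot,\omega)$ is holomorphic near the segment $[0,i\vartheta_0]$. Being constant for real $\theta$, it is constant. Since $\omega_*\notin\Omega_{\alpha_*,i\vartheta_0}(\RR)$, we can take $\tilde d(\alpha,\omega)=\Delta(\alpha,i\vartheta_0,\omega)$.
\end{proof}

\subsection{Proof of Theorem \ref{TH1}}

Suppose that $\cX$ is infinite, and let $\alpha_*$ be its largest accumulation point. By \eqref{near2}, $\alpha_*<2$. By Lemma \ref{LEbd}, there are $(\alpha_n,\omega_n)\in\Sigma$ converging to $(\alpha_*,\omega_*)$ with $\omega_*>0$, and such that $\alpha_n-\alpha_*$ is nonzero with a fixed sign $\varsigma=\pm1$. By Lemma \ref{LEdet}, $\tilde d(\alpha_n,\omega_n)=0$ for $n$ large, and $\tilde d(\alpha_*,\cdot)\not\equiv0$.

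By the Weierstrass preparation theorem and Puiseux's theorem, there are an integer $q\ge1$ and finitely many functions $h_j$, holomorphic near $0$ with $h_j(0)=\omega_*$, such that the zeros of $\tilde d(\alpha_*+\varsigma\tau^q,\cdot)$ near $\omega_*$ are the numbers $h_j(\tau)$. One of these functions, say $h$, is real at infinitely many of the points $\tau_n=|\alpha_n-\alpha_*|^{1/q}$. Hence $h(\bar\tau)=\overline{h(\tau)}$ for all small $\tau$.

Let $\epsilon>0$ be small, and choose $\tau\in\CC$ with $\varsigma\tau^q=\epsilon$. Then also $\varsigma\bar\tau^q=\epsilon$, so $h(\tau)$ and its conjugate are both zeros of $\tilde d(\alpha_*+\epsilon,\cdot)$. By Lemma \ref{LEdet} (i), neither has positive imaginary part. So $h(\tau)$ is real, and $\alpha_*+\epsilon\in\cX$ by Lemma \ref{LEdet} (ii). As this holds for all small $\epsilon>0$, we contradict the choice of $\alpha_*$. \qed

\section{Modulation and monotonicity}

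In this section, $1<\alpha\le2$, so that $\Ha\subset L^\infty$.

\subsection{Modulation}

Fix real functions $Z_1,Z_2\in C_c^\infty$, with $Z_1$ even and $Z_2$ odd, such that $(\Lambda Q,Z_1)=(Q',Z_2)=1$. No nonzero element of $\cN$ is orthogonal to both.

Let $u$ be a solution which, at each time of an interval, is sufficiently close to $Q$ in $\Ha$ after a scaling and a translation. By the usual application of the implicit function theorem (see \cite[Section 4.1]{KMR}), there are $C^1$ functions $\lambda>0$ and $\rho$ such that
\begin{equation}\label{dec}
\eta(t,y)=\lambda^{\frac12}u(t,\lambda y+\rho)-Q(y)\quad\text{satisfies}\quad(\eta,Z_1)=(\eta,Z_2)=0,\quad\|\eta\|_{\Ha}\le\delta.
\end{equation}
Here $\delta$ tends to $0$ with the distance to the soliton family, and it is always assumed to be small. We use the time variable $s$ given by $ds=\lambda^{-1-\alpha}dt$, and we set
$$a=\frac{\lambda_s}\lambda,\qquad b=\frac{\rho_s}\lambda-1,\qquad\nu=\Big(\int\zeta\eta^2\Big)^{\frac12},$$
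$$\mathcal R=f(Q+\eta)-f(Q)-V\eta,\qquad\mathcal F=\int_0^\eta\big(f(Q+r)-f(Q)\big)\,dr.$$
Then
\begin{equation}\label{eqeta}
\eta_s=\partial_y(L\eta-\mathcal R)+a\Lambda(Q+\eta)+b\,\partial_y(Q+\eta),
\end{equation}
\begin{equation}\label{NL}
|\mathcal R|\le C\eta^2,\qquad|\mathcal F|+|\eta(V\eta+\mathcal R)|\le C(V+|\eta|^{2\alpha})\eta^2.
\end{equation}
Define the linearized operator of the modulated flow, and its formal adjoint, by
$$\cA w=\partial_yLw+(w,LZ_1')\Lambda Q+(w,LZ_2')Q',\qquad\cA^*g=-Lg'+(g,\Lambda Q)LZ_1'+(g,Q')LZ_2'.$$

\begin{lemma}\label{LEmod}
We have $|a|+|b|\le C\nu$. For real $g\in C_c^\infty$, we have $|\cA^*g|\le C_g\zeta$ and
\begin{equation}\label{weak}
\Big|\frac d{ds}(\eta,g)-(\eta,\cA^*g)\Big|\le C_g\nu^2.
\end{equation}
\end{lemma}

\begin{proof}
The decay of the kernel of $\DD^\alpha$ gives $|Lg'|\le C_g\zeta$. By \eqref{eqeta} and \eqref{NL},
$$\frac d{ds}(\eta,g)=-(\eta,Lg')+a(\Lambda Q,g)+b(Q',g)+O_g\big(\nu^2+(|a|+|b|)\nu\big).$$
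Taking $g=Z_1$ and $g=Z_2$, we find $a=(\eta,LZ_1')+O(\nu^2)$ and $b=(\eta,LZ_2')+O(\nu^2)$. The lemma follows.
\end{proof}

\subsection{Monotonicity argument}

For $\alpha<2$, recall that $\DD^\alpha w(x)=c_\alpha\,\mathrm{p.v.}\int(w(x)-w(y))|x-y|^{-1-\alpha}dy$ with $c_\alpha>0$. For a nondecreasing function $\mu$, set
$$\mathcal D_\mu(w)=\frac{(1+\alpha)c_\alpha}2\iint\frac{\mu(x)-\mu(y)}{x-y}\,\frac{(w(x)-w(y))^2}{|x-y|^{1+\alpha}}\,dx\,dy\ \ge0.$$
For $\alpha=2$, set $\mathcal D_\mu(w)=3\int\mu'(w')^2$.

\begin{lemma}\label{LEcom}
If $\mu$ and its derivatives are bounded and $w\in H^\infty$ is real, then
$$2\int\mu w\,\partial_x\DD^\alpha w=-\mathcal D_\mu(w)-\int w^2\,\DD^\alpha\mu'.$$
\end{lemma}

\begin{proof}
For $\alpha=2$, integrate by parts. For $\alpha<2$, let $J(x)=c_\alpha(x^2+\epsilon^2)^{-\frac{1+\alpha}2}$ and $A_\epsilon w=(\int J)w-J*w$. Since $J'$ is odd,
$$2\int\mu w\,\partial_xA_\epsilon w=-\Big(\int J\Big)\int\mu'w^2-\iint J'(x-y)(\mu(x)-\mu(y))w(x)w(y).$$
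Use $2w(x)w(y)=w(x)^2+w(y)^2-(w(x)-w(y))^2$ and $\int J'(x-y)(\mu(x)-\mu(y))dy=-J*\mu'(x)$. The right-hand side becomes
$$-\int w^2A_\epsilon\mu'+\frac12\iint J'(x-y)(\mu(x)-\mu(y))(w(x)-w(y))^2.$$
It remains to let $\epsilon\to0$, by dominated convergence.
\end{proof}

\begin{proposition}\label{PRmon}
Let $\mu(s,y)$ be $C^1$ in $s$ and smooth in $y$, and set $m=\partial_y\mu$. Assume that $\mu$, its $y$ derivatives, $\mu_s$ and $ym$ are bounded, locally uniformly in $s$, and that
\begin{equation}\label{adm}
m>0,\qquad\big|\DD^\alpha m\big|\le\tfrac14m.
\end{equation}
Set $[\mu]=\|m\|_{L^\infty}+\|\jb y^{-1}\mu\|_{L^\infty}+\int\mu^2\zeta^2m^{-1}dy$. Then, under \eqref{dec},
\begin{equation}\label{mon}
\frac d{ds}\int\mu\eta^2+\mathcal D_\mu(\eta)+\frac12\int m\eta^2\le C[\mu]\nu^2+\int(\mu_s-aym)\eta^2.
\end{equation}
The constant $C$ and the smallness required of $\delta$ depend only on $\alpha$.
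\end{proposition}

\begin{proof}
From \eqref{eqeta}, Lemma \ref{LEcom} and $\partial_y\mathcal F=(V\eta+\mathcal R)\eta_y+Q'\mathcal R$, we get
\begin{align*}
\frac d{ds}\int\mu\eta^2={}&-\mathcal D_\mu(\eta)-\int\big((1+b)m+\DD^\alpha m\big)\eta^2+\int(\mu_s-aym)\eta^2\\
&+2\int m\big(\eta(V\eta+\mathcal R)-\mathcal F\big)-2\int\mu Q'\mathcal R+2\int\mu\eta\,(a\Lambda Q+bQ').
\end{align*}
To justify this for $\Ha$ solutions, mollify $u-\lambda^{-\frac12}Q(\frac{x-\rho}\lambda)$ in the original variable $x$, compute, integrate in time and remove the mollifier. The dispersive term converges because $\mathcal D_\mu$ is continuous on $\Ha$. The nonlinear term converges to the $H^{\frac12}\times H^{-\frac12}$ pairing of $-2\mu\eta$ with $\partial_y(V\eta+\mathcal R)$. This pairing is continuous in $\eta\in\Ha$, so it may be computed for smooth $\eta$.

By \eqref{NL} and Proposition \ref{PRQ} (i), the first two terms of the second line are bounded by $C\delta^{2\alpha}\int m\eta^2+C[\mu]\nu^2$. By Lemma \ref{LEmod}, the last one is bounded by
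$$C\nu\int|\mu\eta|\zeta\le\frac18\int m\eta^2+C[\mu]\nu^2.$$
We conclude with \eqref{adm} and $|b|\le C\delta$.
\end{proof}

Our weights are built from
$$\zeta_B(y)=\zeta(y/B),\qquad\varphi_B(y)=\int_{-\infty}^y\zeta_B,\qquad\varphi=\varphi_1.$$
For $B\ge1$, we have $\zeta\le\zeta_B\le B^{1+\alpha}\zeta$. We also have $|\DD^\alpha\zeta|\le C\zeta$. This is clear for $\alpha=2$. For $\alpha<2$, split the singular integral at $|x-y|=\frac12\jb x$, and use $|\zeta''|\le C\jb x^{-3-\alpha}$ in the inner region and $\zeta\in L^1$ in the outer one. By scaling, $|\DD^\alpha\zeta_B|\le CB^{-\alpha}\zeta_B$. Hence there is $B_0\geq1$ such that, for $B\ge B_0$, \emph{every positive superposition of translates of $\zeta_B$ satisfies \eqref{adm}}.

\section{Integrated local decay for solutions close to solitons}

We measure the mass of $\eta$ on the right of the soliton by
$$N(s)=\int\varphi(y)\eta^2(s,y)\,dy.$$
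The next estimate requires no assumption on the energy or on the size of $\lambda$.

\begin{proposition}[Local decay]\label{PRloc}
Let $\alpha\in(1,2]\setminus\cX$. There exist $\delta_0,C>0$ such that, if a solution of \eqref{dgBO} satisfies \eqref{dec} on $[s_1,s_2]$ with $\delta\le\delta_0$, then
\begin{equation}\label{loc}
\int_{s_1}^{s_2}\nu^2\,ds\le C\mathcal B,\qquad\text{where}\quad\mathcal B=N(s_1)+\sum_{j=1,2}\Big(|(\eta(s_j),Q)|+\nu^2(s_j)\Big).
\end{equation}
\end{proposition}

We rely on the following linear rigidity result.

\begin{lemma}\label{LEcov}
Let $\alpha\in(1,2]\setminus\cX$. Let $\Gamma$ be a nonnegative trace class operator on $L^2(\RR;\CC)$ such that $\Gamma Z_1=\Gamma Z_2=0$ and $\re(\Gamma\cA^*g,g)=0$ for all $g\in H^{1+\alpha}$. Then $\Gamma=0$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{PRloc}, assuming Lemma \ref{LEcov}]
If the statement fails, there are solutions $\eta_n$ on intervals $[s_{1,n},s_{2,n}]$ with $\delta_n\to0$, $I_n:=\int\nu_n^2\,ds>0$ and $\mathcal B_n/I_n\to0$. For a functional $\Phi$, write
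$$\Av[\Phi(\eta)]=\frac1{I_n}\int_{s_{1,n}}^{s_{2,n}}\Phi(\eta_n(s))\,ds,\qquad\text{so that}\quad\Av[\nu^2]=1.$$

\noindent\textbf{Step 1.} A bound which is uniform in the scale. Let $B\ge B_0$ and $\mu=\varphi_B-\varphi_B(0)$, so that $m=\zeta_B$ and $|\mu|\le\min(|y|,CB)$. We have
\begin{equation}\label{zB}
\zeta_B\ge c\ \text{ for }|y|\le B,\qquad\zeta\le CB^{-1-\alpha}\zeta_B\ \text{ for }|y|\ge B.
\end{equation}
Thus $[\mu]\le2+C\int y^2\zeta^2+CB^{1-\alpha}\int\zeta\le C$, independently of $B$. Distinguishing whether $|ay|\le\frac14$ or not, we find $|ay|\zeta_B\le\frac14\zeta_B+C_B|a|^{1+\alpha}$. Since $|a|\le C\nu$ and $1+\alpha\ge2$, \eqref{mon} gives
$$\frac d{ds}\int\mu\eta^2+\mathcal D_\mu(\eta)+\frac14\int\zeta_B\eta^2\le(C+C_B\delta^2)\nu^2.$$
By conservation of mass, $\|\eta\|^2+2(\eta,Q)$ is constant. Hence
$$\int\mu\eta^2(s_1)-\int\mu\eta^2(s_2)\le\int\varphi_B\eta^2(s_1)+2\varphi_B(0)\big(\eta(s_1)-\eta(s_2),Q\big)\le C_B\mathcal B.$$
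We integrate in $s$, divide by $I_n$ and let $n\to\infty$ with $B$ fixed. By \eqref{zB}, $\mathcal D_\mu$ controls the $\Ha(-B,B)$ seminorm. We obtain
\begin{equation}\label{unif}
\limsup_{n\to\infty}\Av\Big[\int\zeta_B\eta^2+\|\eta\|_{\Ha(-B,B)}^2\Big]\le C_*,\qquad\text{with $C_*$ independent of $B$.}
\end{equation}

\noindent\textbf{Step 2.} The limiting covariance. Let $\mathcal Y\subset L^2$ be the Hilbert space of real functions $g$ with $\zeta^{-\frac12}g\in L^2$. The bilinear forms $\Av[(\eta,g)(\eta,h)]$ are nonnegative and of norm at most $1$ on $\mathcal Y$. Along a subsequence, they converge for all $g,h\in\mathcal Y$ to a form $\gamma(g,h)$. By \eqref{unif} and Bessel's inequality, $\sum_j\gamma(e_j,e_j)\le C_*$ for every finite $L^2$ orthonormal family in $C_c^\infty$. Since $C_c^\infty$ is dense in $\mathcal Y$ and in $L^2$, we have $\gamma(g,h)=(\Gamma g,h)$ on $\mathcal Y$ for a nonnegative trace class operator $\Gamma$ on $L^2$. By \eqref{dec}, $\Gamma Z_1=\Gamma Z_2=0$.

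We claim that $\Gamma\ne0$. By \eqref{zB}, \eqref{unif} and $\Av[\nu^2]=1$, we can fix $B$ such that $\liminf_n\Av[\int_{-B}^B\eta^2]\ge\frac12$. Let $(e_j)$ be an orthonormal basis of $L^2(-B,B)$ contained in $C_c^\infty(-B,B)$. The embedding $\Ha(-B,B)\subset L^2(-B,B)$ is compact, so there is $j_0$ such that, for all $w$,
$$\int_{-B}^Bw^2\le\sum_{j\le j_0}(w,e_j)^2+\frac1{4C_*}\|w\|_{\Ha(-B,B)}^2.$$
Therefore $\sum_{j\le j_0}(\Gamma e_j,e_j)\ge\frac14$.

\medskip
\noindent\textbf{Step 3.} Invariance. Let $g\in C_c^\infty$ be real. By Lemma \ref{LEmod}, $\cA^*g\in\mathcal Y$ and
$$\frac d{ds}(\eta,g)^2=2(\eta,\cA^*g)(\eta,g)+O_g(\delta\nu^2),\qquad(\eta(s_j),g)^2\le C_g\mathcal B.$$
Integrating, dividing by $I_n$ and passing to the limit, we get $(\Gamma\cA^*g,g)=0$. By density and complexification, $\re(\Gamma\cA^*g,g)=0$ for all $g\in H^{1+\alpha}$. Lemma \ref{LEcov} gives $\Gamma=0$, contradicting Step~2.
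\end{proof}

\begin{proof}[Proof of Lemma \ref{LEcov}]
Assume that $\Gamma\neq0$. We first construct an eigenfunction of $\cA$, and then show that it cannot exist.

The operators $\cA$ and $-\cA^*$ differ from the skew-adjoint operator $i\Omega(D)$ by bounded maps $H^1\to L^2$. Moreover, $\|(i\Omega(D)\pm\tau)^{-1}\|_{L^2\to H^1}\to0$ as $\tau\to+\infty$. Fix $\tau$ so large that $\cA\pm\tau$ and $\cA^*\pm\tau$ are isomorphisms $H^{1+\alpha}\to L^2$. Then
$$\mathcal C=(\cA^*+\tau)(\cA^*-\tau)^{-1}$$
is an isomorphism of $L^2$, with adjoint $\mathcal C^*=I+2\tau(\cA-\tau)^{-1}$.

Let $S=\Gamma^{\frac12}$, a Hilbert-Schmidt operator, and let $\mathcal H\neq\{0\}$ be the closure of its range. By assumption, $\|S(\cA^*+\tau)g\|=\|S(\cA^*-\tau)g\|$ for $g\in H^{1+\alpha}$. That is, $\|S\mathcal Ch\|=\|Sh\|$ for $h\in L^2$. Hence there is a unitary operator $U$ on $\mathcal H$ with $US=S\mathcal C$. Taking adjoints, $\mathcal C^*S=SU^*$ on $\mathcal H$.

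By the spectral theorem, some nonzero reducing subspace of $U$ can be identified with $L^2(\sigma)$, for a finite measure $\sigma$ on the unit circle, in such a way that $U^*$ is multiplication by $z$. On this subspace, $S$ is injective and Hilbert-Schmidt. So it has the form
$$Sh=\int h(z)w_z\,d\sigma(z),\qquad w_z\in L^2(\RR),\qquad0<\int\|w_z\|^2d\sigma(z)<\infty.$$
The relations $\mathcal C^*S=SU^*$ and $SZ_j=0$ give $\mathcal C^*w_z=zw_z$ and $(w_z,Z_j)=0$ for $\sigma$-a.e.\ $z$. Choose such a $z$ with $w=w_z\ne0$. Then $(z-1)w=2\tau(\cA-\tau)^{-1}w$. Thus $z\ne1$, $w\in H^{1+\alpha}$, and $\cA w=\tau\frac{z+1}{z-1}w=i\omega w$ with $\omega\in\RR$. In other words, for some $c_1,c_2\in\CC$,
$$\partial_yLw+c_1\Lambda Q+c_2Q'=i\omega w,\qquad(w,Z_1)=(w,Z_2)=0.$$

If $\omega\ne0$, then $\partial_yL-i\omega$ is invertible on $\cN$. So there is $w_0\in\cN$ with $(\partial_yL-i\omega)(w+w_0)=0$. Since $\alpha\notin\cX$, we get $w=-w_0\in\cN$.

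If $\omega=0$, we integrate the equation over $\RR$. Since $Lw\in H^1$ and $\int\Lambda Q\ne0$, we find $c_1=0$. Then $Lw=-c_2Q$, and again $w\in\cN$.

In both cases, the orthogonality conditions give $w=0$, a contradiction.
\end{proof}

\section{Blow up of negative energy solutions}

We now prove Theorem \ref{TH2}. Let $\alpha\in(1,2]\setminus\cX$ and assume \eqref{hyp}. By \eqref{GN}, $\beta>0$. We start with variational estimates, which follow \cite{Me} and \cite[Section 6]{KMR}.

\begin{lemma}\label{LEvar}
If $\beta_0$ is small enough, then $u$ or $-u$ admits the decomposition \eqref{dec} on $[0,T)$, and
\begin{align}
\lambda^\alpha|E_0|+\|\eta\|_{\Ha}^2+|(\eta,Q)|&\le C\beta,\label{en1}\\
\lambda^\alpha|E_0|+\big\|\DD^{\frac\alpha2}\eta\big\|^2&\le C\nu.\label{en2}
\end{align}
\end{lemma}

\begin{proof}
Let $v_n$ satisfy $E(v_n)<0$ and $\|v_n\|\to\|Q\|$. Rescale so that $\|\DD^{\frac\alpha2}v_n\|=\|\DD^{\frac\alpha2}Q\|$. Then $\int|v_n|^{2\alpha+2}\geq c$, so $\|v_n\|_{L^\infty}\ge c$. After translation and extraction, $v_n$ converges weakly in $\Ha$ and locally uniformly to some $v\ne0$. We have $\|v_n-v\|^2\to\|Q\|^2-\|v\|^2<\|Q\|^2$. By the Brezis-Lieb lemma, $E(v)+E(v_n-v)\le o(1)$. Now \eqref{GN} gives $E(v)=0$, $\|\DD^{\frac\alpha2}(v_n-v)\|\to0$ and $\|v\|=\|Q\|$. So the convergence is strong in $\Ha$, and $v$ is a translate of $\pm Q$ by Proposition \ref{PRQ} (ii).

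By the conservation laws and continuity in time, \eqref{dec} therefore holds on $[0,T)$ for $u$ or $-u$, with $\delta\to0$ as $\beta_0\to0$. Using $E(Q)=0$ and \eqref{eqQ}, the conservation laws read
$$\beta=2(\eta,Q)+\|\eta\|^2,\qquad\lambda^\alpha E_0=-2(\eta,Q)+\big\|\DD^{\frac\alpha2}\eta\big\|^2-2\int\mathcal F.$$
We have $|(\eta,Q)|\le C\nu$. By \eqref{NL} and \eqref{GN}, $\int|\mathcal F|\le C\nu^2+C\delta^{2\alpha}\|\DD^{\frac\alpha2}\eta\|^2$. This proves \eqref{en2}.

Adding the two identities gives $\beta+\lambda^\alpha E_0=(L\eta,\eta)+O(\delta\|\eta\|^2)$. Moreover,
$$(Lw,w)\ge c\|w\|_{\Ha}^2-C(w,Q)^2\qquad\text{if }(w,Z_1)=(w,Z_2)=0.$$
Indeed, otherwise a normalized sequence would have a weak limit $w$ orthogonal to $Q,Z_1,Z_2$, with $\int Vw^2\ge1$ and $(Lw,w)\le0$, contradicting \eqref{null}. Since $2|(\eta,Q)|\le\beta+\|\eta\|^2$, estimate \eqref{en1} follows.
\end{proof}

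We take $s=0$ at $t=0$. The variable $s$ then ranges over $[0,\infty)$. Indeed, if it stayed bounded, $|\lambda_s/\lambda|\le C$ would bound $\lambda$ from above and below. Then $T$ would be finite with $u$ bounded in $\Ha$, which is impossible.

\subsection{Proof of Theorem \ref{TH2} (i)}

By \eqref{en2}, Proposition \ref{PRloc} and \eqref{en1},
\begin{equation}\label{glob}
E_0^2\int_0^\infty\lambda^{2\alpha}ds\le C\int_0^\infty\nu^2ds\le C\beta.
\end{equation}
Since $\lambda^{2\alpha}ds=\lambda^{\alpha-1}dt$ and $\|\DD^{\frac\alpha2}u\|$ is comparable to $\lambda^{-\frac\alpha2}$, this proves \eqref{rate}.

For real $g\in C_c^\infty$, the function $s\mapsto(\eta,g)$ is square integrable by \eqref{glob} and Lipschitz by \eqref{weak}. So it tends to $0$. Hence $\eta\rightharpoonup0$ in $\Ha$, and $\nu\to0$ by local compactness. By \eqref{en2}, $\lambda\to0$ and $\|\DD^{\frac\alpha2}\eta\|\to0$. By interpolation with the $L^2$ bound, $\|\eta\|_{L^\infty}\to0$. \qed

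\subsection{Proof of Theorem \ref{TH2} (ii)}

Constants may now depend on $u_0$. By scaling we assume $E_0=-1$, so that $\lambda\le1$ by \eqref{en1} and $\lambda^\alpha\le C\nu$ by \eqref{en2}. We may also assume $1-\frac1\alpha<\kappa<1$. By \eqref{decay} and the decay of $Q$,
\begin{equation}\label{dec0}
\int_r^\infty\eta^2(0,y)\,dy\le C(1+r)^{-\kappa}\qquad\text{for }r\ge0.
\end{equation}
We have to show that $T=\int_0^\infty\lambda^{1+\alpha}ds$ is finite. This is done in three steps.

\medskip
\noindent\textbf{Step 1.} The mass on the right of the soliton. We claim that, for every $X\ge1$ and every interval $J\subset[0,\infty)$,
\begin{equation}\label{right}
\int_J\lambda\,ds\le X\quad\Longrightarrow\quad\int_J\lambda N\,ds\le CX^{1-\kappa}.
\end{equation}
Fix $B=B_0$ and set $R(s)=X/\lambda(s)\ge1$. We apply Proposition \ref{PRmon} with
$$\mu=\int_0^X\varphi_B\Big(y-\frac x\lambda\Big)dx=\lambda\int_0^R\varphi_B(y-r)\,dr,\qquad m=\lambda\int_0^R\zeta_B(y-r)\,dr.$$
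Since $\alpha>1$, $\varphi_B$ is integrable at $-\infty$. Thus $0\le\mu\le C\lambda\min(1+y_+,R)$. Moreover, $m\le C\lambda$ and
$$m\ge c\lambda\zeta\ \text{ for }y\le0,\qquad m\ge c\lambda\ \text{ for }0\le y\le R,\qquad m\ge\lambda R\zeta\ \text{ for }y\ge R.$$
Therefore, uniformly in $X$,
$$[\mu]\le C\lambda\Big(1+\int\zeta+\int\jb y^2\zeta^2+R\int_R^\infty\zeta\Big)\le C.$$
Next, splitting the integral according to whether $|a(y-r)|\le\frac14$ or not,
$$\mu_s-aym=-a\lambda\int_0^R(y-r)\zeta_B(y-r)\,dr\le\tfrac14m+C\lambda|a|^\alpha.$$
Since $\alpha+\frac1\alpha\ge2$, we have $\lambda|a|^\alpha\le C\nu^{\frac1\alpha+\alpha}\le C\nu^2$. So \eqref{mon} gives
$$\frac d{ds}\int\mu\eta^2+\frac14\int m\eta^2\le C\nu^2.$$
At $s=0$, we have $\mu\le C(1+\min(y_+,X))$, so $\int\mu\eta^2\le CX^{1-\kappa}$ by \eqref{dec0} and Fubini's theorem. With \eqref{glob}, we obtain
\begin{equation}\label{wgt}
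\sup_{s\ge0}\int\mu\eta^2+\int_0^\infty\!\!\int m\eta^2\,dy\,ds\le CX^{1-\kappa}.
\end{equation}
Finally, $\varphi(y)\le\varphi_B(y)=m/\lambda+\varphi_B(y-R)\le m/\lambda+\mu/X$. Hence $\lambda N\le\int m\eta^2+\frac\lambda X\int\mu\eta^2$, and \eqref{right} follows from \eqref{wgt}.

\medskip
\noindent\textbf{Step 2.} Decay of the local norm. Set $I(s)=\int_s^\infty\nu^2$. We let $s_2\to\infty$ in \eqref{loc}. Since $|(\eta,Q)|\le C\nu$ and $\nu\to0$, we find
\begin{equation}\label{tail}
I(s)\le C\big(\nu(s)+N(s)\big).
\end{equation}
If $\int_0^\infty\lambda\,ds<\infty$, then $T<\infty$ because $\lambda\le1$, and we are done. Otherwise, define $\sigma_j$ for $j\ge0$ by $\int_0^{\sigma_j}\lambda\,ds=2^j$. Set $J_j=[\sigma_j,\sigma_{j+1}]$ and $I_j=I(\sigma_j)$. Then $\int_{J_j}\lambda^2ds\le\int_{J_j}\lambda\,ds=2^j$.

We multiply \eqref{tail} by $\lambda$ and integrate over $J_j$. Since $I$ is nonincreasing, the Cauchy-Schwarz inequality and \eqref{right} with $X=2^j$ give
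$$2^jI_{j+1}\le C2^{\frac j2}I_j^{\frac12}+C2^{j(1-\kappa)},\qquad\text{and so}\qquad I_{j+1}\le\tfrac14I_j+C2^{-j\kappa}.$$
As $\kappa<1$, induction yields $I_j\le C2^{-j\kappa}$.

\medskip
\noindent\textbf{Step 3.} Conclusion. We have $\int_{J_j}\lambda^{2\alpha}ds\le CI_j\le C2^{-j\kappa}$. By H\"older's inequality,
$$\int_{J_j}\lambda^{1+\alpha}ds\le\Big(\int_{J_j}\lambda\,ds\Big)^{\frac{\alpha-1}{2\alpha-1}}\Big(\int_{J_j}\lambda^{2\alpha}ds\Big)^{\frac\alpha{2\alpha-1}}\le C\,2^{-j\frac{\alpha\kappa-(\alpha-1)}{2\alpha-1}}.$$
The right-hand side is summable in $j$ because $\kappa>1-\frac1\alpha$. Hence $T<\infty$, and Theorem \ref{TH2} is proved. \qed

\end{document}
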